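\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Vortex Line Compression in Ideal Fluids]{Compression of Vortex Lines as a Topological Obstruction to Stability in Ideal Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vorticity field is called compressive if the spacing between neighbouring vortex lines is unboundedly distorted, in an averaged sense, along the lines. This property is frozen into an ideal fluid and does not involve the metric. For every closed Riemannian 3-manifold and every $s>3$ it is shown that, among flows with a given compressive vorticity up to volume-preserving diffeomorphism, the generic one blows up or is unbounded in $H^s$. The growth is carried by short waves travelling along vortex lines. Compressive fields are shown to be dense, which proves Yudovich's conjecture on generic loss of smoothness in $H^s$, $s>3$, on all closed 3-manifolds.
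\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian 3-manifold with volume form $\mu$. The velocity of an ideal fluid filling $M$ obeys
\begin{equation}
\partial_t u+\nabla_u u=-\nabla p,\qquad \nabla\cdot u=0,
\label{eq:euler}
\end{equation}
and its flow $\Phi_t$ carries the vorticity $\omega=\nabla\times u$ with it, $\omega_t=\Phi_{t*}\omega_0$. A smooth solution is therefore confined to a coadjoint orbit
\begin{equation}
\Oo(u)=\{v:\ \nabla\cdot v=0,\ v^\flat=\Xi_*u^\flat+df\},
\end{equation}
where $f$ is a function and $\Xi$ ranges over the identity component of the group of volume-preserving diffeomorphisms. Perturbations within $\Oo(u)$ are called isovortical~\cite{ak}.

We write $H^s$ for the Sobolev space of divergence-free fields, with norm $\|\Lambda^su\|_{L^2}$, where $\Lambda=(1+\Delta)^{1/2}$ and $\Delta$ is the Hodge Laplacian. For $s>5/2$ the solution of \eqref{eq:euler} depends continuously on $u_0\in H^s$, is smooth if $u_0$ is, and continues for as long as its norm stays bounded~\cite{em}. We call $u_0$ \emph{unbounded} if
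\begin{equation}
\sup_{0\le t<T^*}\|u(t)\|_{H^s}=\infty,
\end{equation}
where $T^*\le\infty$ is the lifespan.

Yudovich conjectured that such loss of smoothness is typical, and in particular that it occurs arbitrarily close to any steady flow~\cite{yud,msy}; see~\cite{de} for a survey. In two dimensions Koch~\cite{koch} showed that stretching by $\Phi_t$ leads to instability. Generic growth near stable steady states was obtained by Drivas, Elgindi and Jeong~\cite{dej}, and generic growth on the torus and the plane by Alazard and Said~\cite{as}. In three dimensions stretching again gives a short-wave instability~\cite{fv,lh}. The second variation of the energy on $\Oo(u)$ is indefinite~\cite{rouchon,sv}, which defeats Arnold's test for stability without proving instability. Smooth data that blow up have recently been constructed on $\mathbb{R}^3$ and $\mathbb{T}^3$~\cite{oai,abc}. To treat an arbitrary open set of data one must also deal with time-dependent flows that do no stretching at all, and about which nothing else is known.

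Here we do this using the vortex lines. We define a quantity $\Cc(\omega)\in[0,\infty]$ which measures how strongly neighbouring lines are squeezed together, and call $\omega$ \emph{compressive} if $\Cc(\omega)=\infty$. This depends only on $\omega$ up to diffeomorphism. A single nondegenerate zero, or a single closed line that is hyperbolic or has twist, is enough. We prove the following for every metric on $M$ and every $s>3$.

\medskip
\noindent\textbf{(A)} \emph{If $u$ is smooth and its vorticity is compressive, then the unbounded data form a dense $G_\delta$ subset of the closure of $\Oo(u)$ in $H^s$.}

\medskip
\noindent\textbf{(B)} \emph{Fields with compressive vorticity are $C^\infty$-dense among smooth divergence-free fields, and the unbounded data form a dense $G_\delta$ subset of $H^s$.}

\medskip
By (B), no solution of \eqref{eq:euler} that is bounded in $H^s$, steady or not, is Lyapunov stable in $H^s$. By (A), if it is smooth and its vorticity is compressive then isovortical perturbations already destabilise it. We do not decide between blow-up and growth in infinite time, and we do not treat $5/2<s\le3$ or the $C^\infty$ topology.

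The mechanism is as follows. A disturbance with large wavenumber $N$ across a vortex line travels along the line at a speed of order $1/N$. Where the lines converge its wavelength shrinks and its Sobolev norms increase, much as for inertial waves approaching an attractor~\cite{cs}. This takes a time of order $N$, over which the disturbance may alter the large-scale flow completely. We therefore need a bound on the transmission of waves that holds in every medium the flow could produce.

\section{The Compression of a Vorticity Field}
\label{sec:comp}

Let $\omega$ be smooth, with flow $\varphi^\sigma$. Take a compact interval $I$ on which the line $\sigma\mapsto\varphi^\sigma(x)$ is injective, and a covector $\xi\ne0$ at $x$ with $\xi(\omega)=0$. Near this segment there are flux coordinates $(y_1,y_2,\sigma)$, in which the segment lies on the axis $y=0$ and
\begin{equation}
\omega=\partial_\sigma,\qquad \mu=dy_1\wedge dy_2\wedge d\sigma,\qquad dy_1=\varphi^\sigma_*\xi\ \text{ on the axis}.
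\label{eq:flux}
\end{equation}
Put $e(\sigma)=|\varphi^\sigma_*\xi|$, the reciprocal of the spacing of the vortex surfaces $y_1=\text{const}$. We define
\begin{equation}
\Cc(\omega)=\sup_{x,\xi,I}\ \frac1{|I|^2}\int_Ie^4\,d\sigma\int_Ie^{-4}\,d\sigma .
\label{eq:C}
\end{equation}
A change of metric alters $e$ by a bounded factor. Hence the condition $\Cc(\omega)=\infty$ is independent of the metric, and holds on the whole of a coadjoint orbit if it holds at one point.

\subsection{Zeros}

Suppose $\omega(p)=0$ and $D\omega(p)$ is invertible. This traceless matrix has a real eigenvector $v$, with eigenvalue $\lambda\ne0$. The plane of covectors annihilating $v$ is invariant under $\varphi^\sigma_*$, and the generator has non-zero trace on it. So the plane contains a $\xi$ with $|\varphi^\sigma_*\xi|\asymp\exp(a\sigma)$, $a\ne0$. For any $I$, the segments through $p+\epsilon v$ are embedded when $\epsilon$ is small, and their tangent lines tend to $\mathbb{R}v$. Letting $\epsilon\to0$ and then $|I|\to\infty$ gives $\Cc(\omega)=\infty$.

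Any zero can be made nondegenerate by a $C^\infty$-small change of $u$, since in volume-preserving coordinates every traceless linear field is locally a curl.

\subsection{Closed Lines}
\label{sec:closed}

A hyperbolic closed line carries an exponentially growing covector, and is a limit of non-closed lines in its stable manifold. Again $\Cc(\omega)=\infty$.

Now take a closed line with twist, meaning that its return map has the Birkhoff form
\begin{equation}
P(w)=w\exp i(\alpha+\beta|w|^2)+O(|w|^4),\qquad\beta\neq0 .
\end{equation}
Fix a large $A$ and let $n=\lceil A/\rho^2\rceil$. By Gronwall's inequality, $\rho^{-1}P^k(\rho w)$ differs from $w\exp ik(\alpha+\beta\rho^2|w|^2)$ by $O(\rho)$ in $C^1(|w|\le1)$, uniformly for $k\le n$. None of these iterates with $k\geq 1$ is the identity on an open part of $1/2<|w|<1$, since one with $n/2<k\le n$ would then be so too, and its derivative has size $|\beta|A$. So some point of the annulus does not return within $n$ steps. Along its line the covector $d\arg w$ has $e\asymp1+k\rho^2$, giving $\Cc(\omega)\ge cA^3$. As $A$ is arbitrary, $\omega$ is compressive.

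Any closed line can be made hyperbolic, or given twist, by a $C^\infty$-small change of $u$. Indeed, in a short flow box add $\chi(\sigma)h(y)\,d\sigma$ to $u^\flat$, with $\int\chi=1$, together with the exact form that restores incompressibility. This composes $P$ with the Hamiltonian flow of $\pm h$. A small $h$, quadratic near $0$, makes the line hyperbolic or elliptic with irrational rotation. In the second case a small quartic $h$ gives $\beta\neq0$.

\section{Compression and Dynamics}

\subsection{Reduction to Bounded Motion}

The set $\Bb_R$ of data with $\sup_{t<T^*}\|u(t)\|_{H^s}\le R$ is closed, by continuous dependence, and its solutions are global. If (A) fails, Baire's theorem gives $R,\epsilon_0>0$ and a smooth $u_*$ with compressive vorticity such that
\begin{equation}
\{v\in\Oo(u_*):\ \|v-u_*\|_{H^s}<4\epsilon_0\}\subset\Bb_R .
\label{eq:hyp}
\end{equation}
We assume \eqref{eq:hyp} until the end of Section~\ref{sec:local}, and show that it forces $\Cc(\nabla\times u_*)<\infty$. A constant is called \emph{uniform} if it depends only on $M,s,R,\epsilon_0$.

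Write $\equiv$ for equality of 1-forms modulo exact forms, and $v=O_N(b)$ if $|\nabla^kv|\le C_kbN^k$ for all $k$. Let $Y=O_N(a)$ be divergence-free, with $aN\to0$, and let $\Xi_\lambda$ be its flow. Then $\partial_\lambda\Xi_{\lambda*}u^\flat\equiv\Xi_{\lambda*}(Y\times\omega)^\flat$. It follows that the field $v\in\Oo(u)$ defined by $\Xi_1$ satisfies
\begin{equation}
v^\flat-u^\flat\equiv\beta+O_N(abN)\qquad\text{whenever }(Y\times\omega)^\flat\equiv\beta=O_N(b).
\label{eq:iso}
\end{equation}
Exact forms can be discarded when bounding $\|v-u\|_{H^s}$, as the Leray projection is a contraction.

\subsection{Bounds on Stretching}

We first show that there is a uniform $K$ such that
\begin{equation}
|D\Phi_t(x)|,\ |D\Phi_t(x)^{-1}|\le K\qquad\text{if }\omega_0(x)\ne0,\ t\ge0,
\label{eq:lip}
\end{equation}
for all $u_0\in\Oo(u_*)$ within $2\epsilon_0$ of $u_*$. This is the short-wave argument of~\cite{fv,lh}. Fix $t$. Let $\theta$ be a phase transported by $u$, with $\xi=\nabla\theta$ and $\xi\cdot\omega\ne0$ near $x$ initially. Let $b\perp\xi$ be initially supported near $x$, and solve along trajectories
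\begin{equation}
D_t\xi=-(\nabla u)^T\xi,\qquad D_tb=-\nabla_bu+2\,\frac{\xi\cdot\nabla_bu}{|\xi|^2}\,\xi .
\label{eq:wkb}
\end{equation}
The field
\[
w=N^{-s-1}\re\nabla\times\big(i|\xi|^{-2}\xi\times b\,\exp(iN\theta)\big)
\]
has leading term $N^{-s}\re(b\exp iN\theta)$, and $u+w$ solves \eqref{eq:euler} up to $O(N^{-s-1})$. Since $\xi\cdot\omega\ne0$, the initial value of $b$ is the projection to $\xi^\perp$ of $a\times\omega$ for some $a\perp\xi$. By \eqref{eq:iso} there are then data in $\Oo(u_*)$ which differ from $u_0+w(0)$ by $o(1)$ in $H^s$ and by $o(N^{-s})$ in $L^2$.

Normalise $b$ so that $\|w(0)\|_{H^s}\to\epsilon_0$. By the $L^2$ energy estimate the perturbed solution at time $t$ is $u+w+o(N^{-s})$ in $L^2$, and by \eqref{eq:hyp} it is within $2R$ of $u$ in $H^s$. Pairing with $|\xi|^{2s}b\exp(-iN\theta)$ and then shrinking the support of $b$ we find
\begin{equation}
|\xi_t|^s|b_t|\le(2R/\epsilon_0)\,|\xi_0|^s|b_0|
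\end{equation}
along the trajectory of $x$. By \eqref{eq:wkb} the map $b_0\mapsto b_t$ multiplies area by $|\xi_0|/|\xi_t|$. Choosing the most expanded $b_0$ gives $(|\xi_t|/|\xi_0|)^{s-1/2}\le2R/\epsilon_0$ for a dense set of $\xi_0$. This bounds $D\Phi_t^{-1}$, and \eqref{eq:lip} follows as the determinant is one.

\subsection{Waves on Vortex Lines}

Fix flux coordinates \eqref{eq:flux} for $\omega=\nabla\times u_*$ about a segment $I$. Let $H_0(\sigma)$ be the inverse of the Gram matrix of $(\partial_2,\partial_\sigma)$ on the axis, so that $\det H_0=e^{-2}$. On a slightly larger open interval $\Omega\supset I$, and for $z:\Omega\to\mathbb{C}^2$, put
\begin{equation}
E(z)=\int_\Omega e^{2s}z^*H_0z\,d\sigma,\qquad S=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\end{equation}
In Section~\ref{sec:local} we obtain the following from \eqref{eq:hyp}.

\medskip
\noindent\textbf{(W)} \emph{Given $T>0$ and finitely many $\zeta_j^0\in C_c^\infty(\Omega;\mathbb{C}^2)$, there are a real symmetric matrix $H(\sigma,\tau)$ and weak solutions $z_j\in L^2(\Omega\times(0,T))$ of}
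\begin{equation}
\partial_\tau z_j+\partial_\sigma(SHz_j)=0,\qquad z_j|_{\tau=0}=\partial_\sigma\zeta^0_j,
\label{eq:wave}
\end{equation}
\emph{such that}
\begin{gather}
L^{-1}H_0\le H\le LH_0,\qquad\int_0^T\|H\|^2_{H^{2+b}(\Omega)}\,d\tau\le B,
\label{eq:medium}\\
\frac1T\int_0^T\sum_jE(z_j)\,d\tau\le\Gamma\sum_jE(\partial_\sigma\zeta_j^0).
\label{eq:energy}
\end{gather}
\emph{Here $L$ and $\Gamma$ are uniform, and $b,B>0$ do not depend on the $\zeta^0_j$ or on their number.}

\medskip
The medium $H$ may depend on the data, and has no regularity in time. What restricts it is that it must serve all the $z_j$ at once. In Appendix II we deduce from (W) that, with $m=2s-1$ and $C$ uniform,
\begin{equation}
\int_Ie^{m+2}\,d\sigma\int_Ie^{-m}\,d\sigma\le C\Big(\int_Ie\,d\sigma\Big)^2 .
\label{eq:A2}
\end{equation}
Write $\langle\cdot\rangle$ for the mean over $I$. H\"older's inequality gives $\langle e^m\rangle\langle e\rangle^2\le\langle e^{m+2}\rangle$, so $\langle e^m\rangle\langle e^{-m}\rangle\le C$. As $m>4$ we conclude that $\Cc(\omega)\le C^{4/m}$. This contradiction proves (A).

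\section{Local Structure}
\label{sec:local}

We now prove (W). We use a frequency $N\to\infty$, the slow time $\tau=t/N\in[0,T]$, and the length $r=N^{-1+\epsilon}$, where $\epsilon>0$ will be chosen small. Constants implicit in $\lesssim$ are independent of $N$ and $\tau$. We work on an interval slightly larger than $\Omega$ where necessary.

For $c\in\mathbb{C}^2$ write $c\cdot d=c_1dy_2+c_2d\sigma$ and $c\cdot\partial=c_1\partial_2+c_2\partial_\sigma$. If $H$ is the inverse Gram matrix of $(\partial_2,\partial_\sigma)$, then $c\cdot d$ and $(Hc\cdot\partial)^\flat$ differ by a multiple of $dy_1$. Hence, when the coefficients vary on scales no finer than $r$,
\begin{equation}
\exp(\pm iNy_1)\,c\cdot d\equiv\exp(\pm iNy_1)\big[(Hc\cdot\partial)^\flat+O(1/Nr)\big].
\label{eq:tangent}
\end{equation}

\subsection{Choice of a Vortex Tube}

Let $D$ be a disc about $y=0$, so small that on $2D\times\Omega$ both $|dy_1|$ and the Gram matrix are within a factor of two of their values on the axis. Take $\kappa\in C_c^\infty(2D)$ with $0\le\kappa\le1$ and $\kappa=1$ on $D$, and define $Y$ by
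\begin{equation}
\iota_Y\mu=d\vartheta,\qquad\vartheta=2N^{-s}\kappa(y)\re\sum_j\exp i(Ny_1+jy_2/r)\;\zeta_j^0\cdot d .
\end{equation}
Then $Y=O_N(N^{1-s})$, so its time-one map $\Xi$ tends to the identity in $C^2$. Also $(Y\times\omega)^\flat=\iota_\omega d\vartheta\equiv\partial_\sigma\vartheta$. By \eqref{eq:iso} we obtain $u_0\in\Oo(u_*)$ with
\begin{equation}
u_0^\flat-u_*^\flat\equiv\partial_\sigma\vartheta+O_N(N^{2-2s}).
\label{eq:data}
\end{equation}
As (W) is homogeneous we may take $\sum E(\partial_\sigma\zeta_j^0)=c\epsilon_0^2/|D|$. For a small uniform $c$, \eqref{eq:tangent} gives $\|u_0-u_*\|_{H^s}\le\epsilon_0$ when $N$ is large.

From now on $u$, $\omega$ and $\Phi$ belong to the solution with these data. Let $X_t:2D\times\Omega\to M$ be the flux chart followed by $\Phi_t\circ\Xi$. It preserves volume, $DX_t$ and its inverse are bounded by \eqref{eq:lip}, and
\begin{equation}
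\partial_tX=u\circ X,\qquad\partial_\sigma X=\omega\circ X .
\label{eq:X}
\end{equation}
Let $H^N$ be the inverse Gram matrix of $(\partial_2X,\partial_\sigma X)$. It satisfies the first bound in \eqref{eq:medium} with $L=4K^2$.

By \eqref{eq:X}, differentiating the pulled-back metric in $\sigma$ amounts to applying $\mathcal{L}_\omega$. So $\partial_\sigma^2H^N$ is a sum of terms $k(X,DX)\,Q\circ X$, with $k$ smooth and $Q$ a product of two derivatives of $\omega$ of total order at most two. Since $s>3$, $Q$ is bounded in $H^{b_1}$ for some $0<b_1\le1/2$, and hence in some $L^p$, $p>2$. The same is true of $Q\circ X$, as $X$ is bi-Lipschitz. The increment of $DX$ over a step $h$ in $\sigma$ is bounded and is $O(h)$ in $L^2$, so it is $O(h^{2/q})$ in $L^q$ for $q\geq2$. Thus the increments of $\partial_\sigma^2H^N$ in $L^2$ are bounded by a power of $h$, and for some $b>0$
\begin{equation}
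\int_D\|H^N(y,\cdot,\tau)\|^2_{H^{2+b}(\Omega)}\,dy\le B_1,
\label{eq:reg}
\end{equation}
where $B_1$ is independent of $\tau$, of the $\zeta^0_j$ and of large $N$.

Split $u=u_r+u'$, where $u_r$ is the spectral projection to $\Lambda\le1/r$. Put $\omega'=\nabla\times u'$ and
\begin{equation}
F=|\Lambda^su|+|\nabla^2u|+|\nabla^3u|+r^{-s}|u'|+r^{1-s}|\omega'| .
\end{equation}
The $L^2$ norm of $F$ is at most a uniform constant. Apply the weak-type maximal inequality to $y\mapsto\iint F^2\circ X\,d\sigma d\tau$, and Chebyshev's inequality to the time integral of \eqref{eq:reg}. This gives $y^*\in D$, depending on $N$, such that $H^N(y^*,\cdot)$ satisfies \eqref{eq:medium} and
\begin{equation}
\frac1T\int_0^Tm_\delta^2\,d\tau\le\frac{C\delta^2}{|D|}\quad\text{for all }\delta,\qquad m_\delta(\tau)=\|F\circ X_t\|_{L^2(|y-y^*|<\delta)},
\label{eq:max}
\end{equation}
with $C$ uniform. We call $y=y^*$ the core, and from now on evaluate $H^N$ there. The functions
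\begin{equation}
f=m_{5r}/r,\qquad g=1+\sup_{\delta\le1}\delta^{-3/4}m_\delta
\end{equation}
are bounded in $L^2(0,T)$, the second by summing over dyadic $\delta$.

Let $p$ lie on the image of the core, and let $u^{(2)}$ be the quadratic Taylor polynomial of $u$ in normal coordinates at $p$. On the ball of small radius $\delta$ about $p$ we have $\|F\|_{L^2}\lesssim g\delta^{3/4}$. The Poincar\'e and Sobolev inequalities on dyadic balls then give, on that ball,
\begin{equation}
|\nabla^2u^{(2)}|\lesssim g,\qquad|u-u^{(2)}|+\delta|\nabla(u-u^{(2)})|\lesssim g\,\delta^{9/4}.
\label{eq:taylor}
\end{equation}

\subsection{Smoothing the Tube}

Fix a point $x$ of the core, and use the moving chart $v\mapsto\exp_{X_t(x)}(DX_t(x)v)$. In this chart the fluid velocity vanishes at $v=0$ together with its first derivative. By \eqref{eq:taylor} it is $Q_t(v)+O(g|v|^{9/4})$, with $Q_t$ homogeneous quadratic and $|Q_t|\lesssim g$. Its flow is uniformly bi-Lipschitz near $0$. We apply Appendix I, using a multiple of $\int g\,dt\lesssim N$ as time. This gives $0<\beta\le1/4$, independent of small $\epsilon$, such that
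\begin{equation}
X_t(x+v)=X_t(x)+DX_t(x)v+O(r^{1+\beta}),\qquad|v|\lesssim r,
\label{eq:affine}
\end{equation}
where $M$ is regarded as a submanifold of a Euclidean space.

Let $\pi$ be the nearest-point projection to $M$. Let $k_r$ be a compactly supported mollifier of width $r$ in $(y,\sigma)$, with vanishing first and second moments, and put
\begin{equation}
\Psi_t=\pi\circ(k_r*X_t)\qquad\text{on }|y-y^*|<5r .
\end{equation}
By \eqref{eq:affine} we have $\Psi=X+o(r)$ and $D\Psi=DX(y^*,\sigma)+o(1)$, so $\Psi_t$ is an embedding, and $|D^{k+1}\Psi|\lesssim r^{-k}$. Moreover, for a quadratic polynomial $P$,
\begin{equation}
k_r*(P\circ X)-P\circ(k_r*X)=O(|D^2P|\,r^{2+\beta}).
\end{equation}
Applied to the Taylor polynomial of $\pi$ this gives $k_r*X=\Psi+O(r^{2+\beta})$. We apply it also to the quadratic Taylor polynomial of $u\circ\pi$ and the linear one of $\omega\circ\pi$. By \eqref{eq:X} and \eqref{eq:taylor}, the fields $\bar u=\partial_t\Psi\circ\Psi^{-1}$ and $\bar\omega=\partial_\sigma\Psi\circ\Psi^{-1}$ then satisfy
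\begin{equation}
|u-\bar u|\lesssim g\,r^{2+\beta},\qquad|\omega-\bar\omega|\lesssim g\,r^{1+\beta}.
\label{eq:close}
\end{equation}

We now use $\Psi_t$ to regard $(y,\sigma)$ as coordinates on $M$, and put $\hat y=(y-y^*)/r$. Call a field \emph{slow} if its $k$th derivatives are $O(r^{-k})$ for all $k$; examples are $\bar u$, $\bar\omega$, $u_r$ and $\nabla\times u_r$. A \emph{packet} is a field $A\exp(-iNy_1)$, with $A$ slow and supported in a fixed compact set of $(\hat y,\sigma)\in(-\pi,\pi)^2\times\Omega$. Each integration by parts gains a factor $Nr=N^\epsilon$, so the integral of a packet against a slow field is $O(N^{-\infty})$.

For the same reason the Fourier transform of a packet, in a chart, is negligible away from frequencies comparable to $N$. On those frequencies the kernel of $\Lambda^{-s}$ decays rapidly on the scale $1/N$. Freezing the amplitude and linearising the phase on that scale, we see that $\Lambda^{-s}$ multiplies a packet by $(N|dy_1|)^{-s}$, up to $o(N^{-s}r)$ in $L^2$. The result is $O(N^{-\infty})$ outside $X_t(|y-y^*|<5r)$. Pairing with $\Lambda^su$ gives
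\begin{equation}
\frac{N^s}{r^2}\Big|\int_Mu\cdot A\exp(-iNy_1)\,\mu\Big|\le\Big(\frac1r\big\||dy_1|^{-s}A\big\|_{L^2}+o(1)\Big)f+o(1).
\label{eq:packet}
\end{equation}

\subsection{The Wave Equation}

For a compactly supported $\mathbb{C}^2$-valued profile $a(\hat y,\sigma)$ define a divergence-free packet $Y_a$ by
\begin{equation}
\iota_{Y_a}\mu=d\vartheta_a,\qquad\vartheta_a=N^{-1}\exp(-iNy_1)\,Sa\cdot d .
\end{equation}
Its amplitude is $a\cdot\partial+o(1)$. Define a distribution $z^N(\tau)$ by
\[
\langle z^N,a\rangle=N^sr^{-2}\int_Mu\cdot Y_a\,\mu .
\]
Since $\vartheta_a$ is transported by $\bar u$, \eqref{eq:euler} gives the exact identity
\begin{equation}
\frac d{dt}\int_Mu\cdot Y_a\,\mu=\int_M(u-\bar u)\cdot(\bar\omega\times Y_a)\,\mu+\int_M\big((u-\bar u)\times(\omega-\bar\omega)\big)\cdot Y_a\,\mu .
\label{eq:exact}
\end{equation}

In the last term, $(u-\bar u)\times(\omega-\bar\omega)$ is a slow field plus
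\[
u'\times(\omega-\bar\omega)+(u-\bar u)\times\omega'-u'\times\omega' .
\]
By \eqref{eq:close} this term contributes to $\partial_\tau\langle z^N,a\rangle$ at most a constant times
\begin{equation}
N^{s+1}\big(r^{s+1+\beta}gf+r^{2s-1}f^2\big)+o(1).
\end{equation}
We fix $\epsilon$ so small that this tends to zero in $L^1(0,T)$.

In the other term $\bar u$ is slow and may be dropped, while $(\bar\omega\times Y_a)^\flat\equiv-\partial_\sigma\vartheta_a$. Let $H^N_\delta$ be the mollification of $H^N$ in $\sigma$ at a fixed scale $\delta$; it is within $O(\delta)$ of $H^N$ in $L^2$. Using \eqref{eq:tangent}, and \eqref{eq:packet} for the errors, we find
\begin{equation}
\langle z^N(\tau),a\rangle-\langle z^N(0),a\rangle=-\int_0^\tau\langle z^N,H^N_\delta S\partial_\sigma a\rangle\,d\tau'+O(\delta)+o(1).
\label{eq:weak}
\end{equation}
By \eqref{eq:data}, along a subsequence,
\[
z^N(0)\to\sum_j\lambda_j\exp(ij\hat y_2)\,\partial_\sigma\zeta_j^0,\qquad|\lambda_j|=1 .
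\]
By \eqref{eq:packet} the integrand in \eqref{eq:weak} is $\lesssim1+f$ for large $N$, with a constant independent of $\delta$. So along a further subsequence $z^N(\tau)\to z(\tau)$ as distributions, uniformly in $\tau$, and $H^N\rightharpoonup H$ weakly-$*$. The limit $H$ satisfies \eqref{eq:medium} and does not depend on $\hat y$. From \eqref{eq:packet}, \eqref{eq:max} and \eqref{eq:lip} we obtain by duality
\begin{equation}
\frac1T\int_0^T\!\!\int E\big(z(\hat y,\cdot,\tau)\big)\,d\hat y\,d\tau\le\frac C{|D|},
\end{equation}
with $C$ uniform.

The profiles $H^N_\delta S\partial_\sigma a$ range over a bounded set of test functions, so we may let $N\to\infty$ in \eqref{eq:weak}, and then $\delta\to0$. As $S^T=-S$ the result is $\partial_\tau z+\partial_\sigma(SHz)=0$. The Fourier coefficients of $z$ in $\hat y$, divided by the $\lambda_j$, are the required $z_j$. This proves (W).

\section{Global Structure}

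We turn to (B). Once density is known the rest follows from (A): each closed set $\Bb_R$ has empty interior in $H^s$, and Baire's theorem applies.

By Section~\ref{sec:comp} we need only consider $\omega$ without zeros or closed lines. The helicity $\int u\cdot\omega\,\mu$ is a non-trivial quadratic form, so after a preliminary perturbation we may assume that it is non-zero. We show that \emph{a vorticity field with non-zero helicity, no zeros and no closed lines is compressive}. Suppose instead that $\Cc(\omega)<\infty$.

Given $x$ and $I$, put on the plane of covectors annihilating $\omega(x)$ a Euclidean norm within a factor $\sqrt2$ of $\xi\mapsto\langle e^4\rangle^{1/4}$. Let $A(\sigma)$ be $\varphi^\sigma_*$ acting on this plane. Then $\langle|A|^4\rangle\lesssim1$, and $\langle|A\xi|^{-4}\rangle\lesssim1$ for unit $\xi$. The mean of $|A\xi|^{-2}$ over unit $\xi$ is $1/|\det A|$, and $|\det A|$ is proportional to $|\omega(\varphi^\sigma x)|$. Hence $|\det A|\asymp1$ and $|A^{-1}|\lesssim|A|$.

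Let $P(x,\sigma)$ be the map induced by $D\varphi^\sigma(x)$ on $TM/\mathbb{R}\omega$. We have shown that $|P(\varphi^\sigma x,\sigma'-\sigma)|^4$ has bounded mean over $I\times I$. Integrating in $x$, we find that for $T\ge2$
\begin{equation}
W_T(x)=\Big(\frac1T\int_0^{2T}|P(x,\sigma)|^4d\sigma\Big)^{1/4}\quad\text{is bounded in }L^4(M).
\end{equation}
Note also that $W_T\gtrsim1$. Let $x,x'$ be within a small distance $\rho$ of each other, and average over the broken geodesics that join them through a point of the ball $B_\rho(x)$. Since $\mathrm{dist}^{-2}\in L^{4/3}$, one of these paths $\gamma$ has $\int_\gamma W_T\lesssim\rho^{1/4}$.

Put $\lambda=\omega^\flat/|\omega|^2$. For a unit vector $v$ we have $\partial_\sigma\lambda(D\varphi^\sigma v)=d\lambda(\omega,D\varphi^\sigma v)$, which is $O(|P|)$. So for $1\le\sigma\le2T$,
\begin{equation}
|\lambda(D\varphi^\sigma v)|\lesssim TW_T,\qquad|P|\lesssim T^{1/4}W_T .
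\end{equation}
Solve $\sigma'(l)=-\lambda(D\varphi^{\sigma(l)}\gamma'(l))$ with $\sigma(0)=T$. If $\rho$ is small, independently of $T$, then $\sigma(l)$ stays in $[T/2,2T]$; call its final value $T'$. The curve $\varphi^{\sigma(l)}\gamma(l)$ is orthogonal to $\omega$, so its length is $O(T^{1/4})$. The form $du^\flat=\iota_\omega\mu$ vanishes on the vortex surface between $\gamma$ and this curve. By Stokes' theorem, the circulation $a(x,T)=\int_0^T(u\cdot\omega)(\varphi^\sigma x)\,d\sigma$ satisfies
\begin{equation}
a(x,T)=a(x',T')+O(T^{1/4}).
\label{eq:circ}
\end{equation}

Say the helicity is positive, the other sign being the same. By the ergodic theorem $\liminf a(x,T)/T>0$ for some $x$, and by \eqref{eq:circ} and connectedness this holds for every $x$. So $u\cdot\omega$ has positive mean for every invariant probability measure. By compactness there is then a $T$ with $a(\cdot,T)>0$ everywhere. As in~\cite{sullivan,mcduff}, the form
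\begin{equation}
\alpha=\frac1T\int_0^T\varphi^{\sigma*}u^\flat\,d\sigma
\end{equation}
has $d\alpha=\iota_\omega\mu$ and $\alpha(\omega)>0$. It is a contact form whose Reeb field is parallel to $\omega$. Every Reeb field on a closed 3-manifold has a closed orbit, by Taubes' theorem~\cite{taubes}. This contradiction proves (B).

\section{Appendix I}

Consider a vector field near $0\in\mathbb{R}^3$, for $0\le t\le T$, of the form
\begin{equation}
V_t(v)=Q_t(v)+\mathcal{E}_t(v),\qquad|Q_t|\le1,\quad|\mathcal{E}_t(v)|\le|v|^{9/4},
\end{equation}
where $Q_t$ is homogeneous quadratic and is measured in a Euclidean norm. Suppose that the flow between any two times is $K$-bi-Lipschitz on a fixed ball about $0$. We show that there are $\gamma<1$ and $C$, depending only on $K$ and the ball, such that the flow from time $0$ satisfies
\begin{equation}
|\psi_t(v)-v|\le C|v|\big(T^\gamma|v|+T|v|^{5/4}\big).
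\label{eq:flat}
\end{equation}
We use Young's inequality~\cite{young}. For H\"older seminorms of exponent $\gamma>1/2$,
\begin{equation}
\Big|\int_t^{t'}h\,dq-h(t)\big(q(t')-q(t)\big)\Big|\le C_\gamma[h]_\gamma[q]_\gamma|t'-t|^{2\gamma}.
\label{eq:young}
\end{equation}

Let $q(t)=\int_0^tQ$. It is enough to show that $[q]_\gamma\le C$ for some $\gamma\in(1/2,1)$. Indeed, rescale time by $T$ and space by $|v|$. Then \eqref{eq:young} gives for the trajectory $w$
\[
[w]_\gamma\le CT^\gamma|v|(1+[w]_\gamma)+CT|v|^{5/4}.
\]
This proves \eqref{eq:flat} when $T^\gamma|v|$ is small, and otherwise \eqref{eq:flat} follows from the Lipschitz bound.

If there were no such $\gamma$ and $C$, there would be examples with $\gamma_n\to1$ and $A_n=[q]_{\gamma_n}\to\infty$. The seminorm is attained on an interval, whose length $T_n$ is at least $1$ because $|Q_t|\le1$. Rescale that interval to $[0,1]$ and space by $\rho_n=1/(A_nT_n^{\gamma_n})$. The trajectories then satisfy
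\begin{equation}
dw=dq_n(w)+O\big(T_n\rho_n^{5/4}|w|^{9/4}\big)\,dt,\qquad[q_n]_{\gamma_n}=|q_n(1)-q_n(0)|=1,
\end{equation}
and $T_n\rho_n^{5/4}\to0$. A subsequence of $q_n-q_n(0)$ converges to a 1-Lipschitz curve whose endpoints are a unit distance apart. This must be a segment $tQ$, with $|Q|=1$.

The trajectories satisfy $|w|\le K|w(0)|$. By \eqref{eq:young} on short intervals they are bounded in $C^{2/3}$, and by \eqref{eq:young} with exponent $3/5$ they converge to solutions of $\dot w=Q(w)$. So the flow $\phi^t$ of $Q$ exists on all of $\mathbb{R}^3$ for $0\le t\le1$ and is $K$-bi-Lipschitz. Homogeneity gives $\phi^1(cv)=c\phi^c(v)$, and differentiating at $c=1$,
\begin{equation}
D\phi^1(v)\,v=\phi^1(v)+D\phi^1(v)\,Q(v).
\end{equation}
Hence $|Q(v)|\le(1+K^2)|v|$ for all $v$, so $Q=0$, a contradiction.

\section{Appendix II}

We deduce \eqref{eq:A2} from (W). Write $I=[\sigma_-,\sigma_+]$, take $\sigma_*$ in its interior, and put
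\begin{equation}
\Theta=\int_Ie,\qquad V=\int_{\sigma_-}^{\sigma_*}e^{-m},\qquad U=\int_{\sigma_*}^{\sigma_+}e^{m+2},\qquad T=4L\Theta .
\end{equation}
We will show that
\begin{equation}
UV\le C\Theta^2,
\label{eq:UV}
\end{equation}
with $C$ uniform. Reflecting $\sigma$ replaces $S$ by $-S$, which does not affect the argument, so the same holds with the two sides of $\sigma_*$ exchanged. Choosing $\sigma_*$ to halve $\int_Ie^{m+2}$ and adding the two inequalities gives \eqref{eq:A2}.

\subsection*{The data}

Let $G=eH_0$ and $|z|_G^2=z^*Gz$, so that $E(z)=\int e^m|z|_G^2$. As $\det G=1$ we have $G^{1/2}SG^{1/2}=S$. Let $v=G^{-1/2}v_+$, where $v_+$ is a unit vector with $Sv_+=v_+$. Then $|v|_G=v^*Sv=1$. Fix a real, non-zero $h\in C_c^\infty(0,1)$ and, for a large integer $J$, take
\begin{equation}
\zeta_j^0=h(J\nu-j)\,v,\qquad\nu(\sigma)=\frac1V\int_{\sigma_-}^\sigma e^{-m},\qquad0\le j<J .
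\end{equation}
These have disjoint supports in $(\sigma_-,\sigma_*)$, and $E(\partial_\sigma\zeta^0_j)\le CJ/V$ for large $J$.

Let $H$ and $z_j$ be given by (W), and put $\zeta_j=\zeta_j^0-\int_0^\tau SHz_j$. For $c\in\mathbb{C}^J$ the function $\zeta=\sum c_j\zeta_j$ lies in $H^1(\Omega\times(0,T))$, with
\begin{equation}
\partial_\sigma\zeta=z=\sum c_jz_j,\qquad\partial_\tau\zeta+SH\partial_\sigma\zeta=0 .
\end{equation}
We will choose a unit vector $c$ for which the wave must cross a certain point but cannot do so at low frequency. Below, $C$ is uniform, while $O(\cdot)$ and $o(\cdot)$ refer to $J\to\infty$.

\subsection*{A conservation law}

Take $\eta\in C_c^\infty(\Omega)$, with $0\le\eta\le1$ and $\eta=1$ near $I$, and put $Z=\eta\zeta$. Regard $\Omega$ as an arc of a circle, and extend $H_0$ and $H$ from the support of $\eta$ so that \eqref{eq:medium} persists. Let $\Hh$ be the Hilbert transform and $|\partial|=\Hh\partial_\sigma$. Define
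\begin{equation}
\rho=\re Z^*S|\partial|Z,\qquad\jmath=\re Z^*H|\partial|Z .
\end{equation}
Where $\eta=1$, a direct calculation gives
\begin{equation}
\partial_\tau\rho+\partial_\sigma\jmath=\re Z^*\big(|\partial|(H\eta'\zeta)-\partial_\sigma[\Hh,H]\partial_\sigma Z\big).
\label{eq:law}
\end{equation}
At $\tau=0$ we have $Z=\phi v$ with $\phi=\sum c_jh(J\nu-j)$. As $[|\partial|,v]$ is bounded, $\int\rho=\int\bar\phi|\partial|\phi+O(1/J)$. Write the last integral as a double integral of $|\phi(\sigma)-\phi(\sigma')|^2$ and keep only the $J$ diagonal blocks. By scale invariance,
\begin{equation}
\int\rho(\sigma,0)\,d\sigma\ge c_0-o(1),
\label{eq:start}
\end{equation}
where $c_0>0$ depends only on $h$.

By \eqref{eq:energy} there is $T'\in[T/2,T]$ with $\sum E(z_j(T'))=O(J^2)$. Let $W=e^{m/2}G^{1/2}$ and consider the Hermitian forms
\begin{equation}
q_\sigma(c)=\int_0^T\big(|W\eta z|^2+|\Hh(W\eta z)|^2\big)(\sigma,\tau)\,d\tau .
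\end{equation}
By \eqref{eq:energy}, $\int\tr q_\sigma\,d\sigma\le CTJ^2/V$. So there is a set of $\sigma_1\in(\sigma_*,\sigma_+)$ of positive measure on which
\begin{equation}
\tr q_{\sigma_1}\le\frac{CTJ^2}{UV}\,e(\sigma_1)^{m+2}.
\label{eq:point}
\end{equation}
We fix one at which the almost everywhere identities used below hold.

Let $\chi_0$ be a smooth step, equal to $0$ below $-1$ and to $1$ above $0$, whose derivative is the square of a smooth function. For small $\delta>0$ put
\begin{equation}
\chi=\chi_0\big((\ell(\sigma)-a\tau)/\delta\big),\qquad\ell(\sigma)=\int_{\sigma_-}^\sigma e,\qquad a=\ell(\sigma_1)/T'\le\frac1{2L}.
\end{equation}
This step moves from $\sigma_-$ to $\sigma_1$ more slowly than any wave. Precisely,
\[
S\partial_\tau\chi+H\partial_\sigma\chi=\varpi^2A,\qquad A=eH-aS\ge G/2L,
\]
with $\varpi$ smooth. Multiply \eqref{eq:law} by $\chi$ and integrate over $\sigma<\sigma_1$, $\tau<T'$. With \eqref{eq:start} we obtain
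\begin{equation}
\int_0^{T'}\!\jmath(\sigma_1,\tau)\,d\tau\ge c_0-o(1)-\int_{I_\delta}|\rho(\sigma,T')|\,d\sigma+\re\iint\varpi^2Z^*A|\partial|Z-|\mathcal{R}| .
\label{eq:balance}
\end{equation}
Here $I_\delta$ is an interval of length $O(\delta)$ ending at $\sigma_1$, and $\mathcal{R}$ comes from the right-hand side of \eqref{eq:law}.

\subsection*{The errors}

Call a quantity \emph{negligible} if for every $\epsilon>0$, once $J$ is large, it is at most $\epsilon\|\zeta\|^2_{H^1}/J$ for all $c$ in a subspace of codimension at most $\epsilon J$. We show that $|\mathcal{R}|$ and the negative part of the double integral in \eqref{eq:balance} are negligible.

We use a theorem of Birman and Solomyak~\cite{bs}. On a rectangle, given $0\le P\in L^2$ and $n\geq1$, there is a subspace of $H^1$ of codimension at most $n$ on which
\begin{equation}
\iint P|w|^2\le\frac{C'}n\|P\|_{L^2}\|w\|^2_{H^1},
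\label{eq:BS}
\end{equation}
where $C'$ depends only on the rectangle. Let $w$ be any of $Z$, $\eta'\zeta$ and $[\varpi,|\partial|]Z$, each of which has $H^1$ norm $O(\|\zeta\|_{H^1})$. Then $\int\|w\|^2_{H^{-1/2}}d\tau$ is negligible. Indeed, the Fourier modes above $k$ contribute $O(k^{-1})\iint|w|^2$, to which \eqref{eq:BS} applies. The remaining modes contribute $o(J^{-1})\|w\|^2_{H^1}$ once they are required to vanish at $\lceil J^{3/4}\rceil$ equally spaced times. So it suffices to bound each error by multiples of these integrals, together with terms $\iint P|w|^2$ in which $\|P\|_{L^2}$ can be made arbitrarily small, independently of $J$.

Split $H=H_<+H_>$, where $H_>=\sum_{k>n}H_k$ and $H_k$ is the dyadic piece of frequency $2^k$ in $\sigma$. By \eqref{eq:medium}, $H_<$ has bounded $\sigma$-derivatives of all orders, $H_>$ is bounded, and the functions
\[
|H_>|,\qquad\big||\partial|(eH_>)\big|,\qquad P_n=\sum_{k>n}4^k|H_k|
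\]
are all $O(2^{-nb})$ in $L^2$.

The operator $|\partial|$ is smoothing from the support of $\eta'$ to a neighbourhood of $I$, and $\partial_\sigma[\Hh,H_<]\partial_\sigma$ is smoothing. After an application of Cauchy--Schwarz, these parts of $\mathcal{R}$ have the required form. The commutator $[\Hh,H_k]$ only couples frequencies of opposite sign, which are therefore $O(2^k)$. On such frequencies $\partial_\sigma$ and $|\partial|$ are dominated by a multiple of $2^k\Mm$, where $\Mm$ is the maximal function in $\sigma$. By the Fefferman--Stein inequality~\cite{fs}, the rest of $\mathcal{R}$ is at most a constant times
\begin{equation}
\iint P_n(\Mm Z)^2\lesssim\iint(\Mm P_n)|Z|^2,
\end{equation}
which is also of the required form.

For the double integral put $\tilde Z=\varpi Z$. The integrand is
\[
\re\tilde Z^*A|\partial|\tilde Z+\re\tilde Z^*A[\varpi,|\partial|]Z .
\]
As $A$ is positive definite, the pointwise identity of C\'ordoba and C\'ordoba~\cite{cc} gives, for some $c_1>0$,
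\begin{equation}
2\re\int\tilde Z^*A|\partial|\tilde Z\,d\sigma\ge c_1\|\tilde Z\|^2_{\dot H^{1/2}}+\int\tilde Z^*(|\partial|A)\tilde Z\,d\sigma .
\end{equation}
In the last term, and in the commutator term, the part $eH_>$ of $A$ gives a small potential. The smooth part gives $O(\|\tilde Z\|_{H^{1/2}}\|Z\|_{H^{-1/2}})$, which the positive term absorbs at the cost of a multiple of $\|Z\|^2_{H^{-1/2}}$.

\subsection*{The choice of wave}

A non-negative Hermitian form on $\mathbb{C}^J$ is at most $8/J$ times its trace on the unit vectors of a subspace of codimension at most $J/8$. We use this three times, to arrange that
\begin{equation}
q_{\sigma_1}(c)\le\frac8J\tr q_{\sigma_1},\qquad\|\zeta\|^2_{H^1}=O(J),\qquad\|\zeta(\cdot,T')\|^2_{H^1}=O(J).
\end{equation}
We require $\zeta(\sigma_1,\cdot)$ to vanish at $\lfloor J/16\rfloor$ equally spaced times, and $\zeta(\cdot,T')$ to vanish at as many equally spaced points of $I_\delta$. With at most $J/8$ further conditions we make the negligible terms $o(1)$. The total codimension is at most $3J/4$, so there is a unit vector $c$ with all of these properties.

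By Poincar\'e's inequality, the integral over $I_\delta$ in \eqref{eq:balance} is $O(\delta)$, with a constant independent of $\delta$. Write $e_1=e(\sigma_1)$, and $\|\cdot\|$ for the $L^2(d\tau)$ norm of $|\cdot|_G$ at $\sigma_1$. Since $|\partial_\tau\zeta|_G\le Le^{-1}|z|_G$, Poincar\'e's inequality also gives
\begin{equation}
\|Z\|\le\frac{CT}J\,e_1^{-1-m/2}\,q_{\sigma_1}(c)^{1/2}=O(J^{-1/2}).
\end{equation}
At $\sigma_1$, the function $W|\partial|Z$ differs from $\Hh(W\eta z)$ by smoothing operators applied to $Z$ and $\eta'\zeta$. Hence
\[
\||\partial|Z\|\le e_1^{-m/2}q_{\sigma_1}(c)^{1/2}+o(1).
\]
Using \eqref{eq:point} we find
\begin{equation}
\int_0^{T'}\!\jmath(\sigma_1,\tau)\,d\tau\le\frac L{e_1}\,\|Z\|\,\||\partial|Z\|\le\frac{CT^2}{UV}+o(1).
\end{equation}
Insert this in \eqref{eq:balance}, and let $J\to\infty$ and then $\delta\to0$. The result is $c_0\le CT^2/UV$, which is \eqref{eq:UV}.

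\end{document}
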